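# Optimal regularity and generic smoothness of the free boundary for the Hele-Shaw model with active motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop a regularity theory, in every dimension $d\ge2$, for the tumor growth model of Perthame, Quirós, Tang and Vauchelet, and for the elliptic–parabolic equation of partially saturated flow. We find the optimal modulus of continuity of the density, including its constant. It is of order $1/\log\log(1/r)$ for $d\geq3$, and the density need not be Hölder continuous in any dimension $d\ge2$. We prove a local regularity theorem for flat free boundaries of arbitrary weak solutions. Finally, for almost every time the tumor boundary is $C^\infty$ outside a closed set of zero $(d-2)$-dimensional measure. In the plane it is therefore smooth for almost every time.

## 1. Introduction

Perthame, Quirós, Tang and Vauchelet [14] studied the limit $k\to\infty$ of
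$$\partial_tn_k-\Delta(n_k^k+\nu n_k)=n_kG(p_k),\qquad p_k=\tfrac k{k-1}n_k^{k-1},$$
in $\mathbb R^d\times(0,\infty)$. Here $\nu>0$, $G\in C^1$, $G'<0$ and $G(P_M)=0$. The data satisfy $0<n^{ini}\in L^1\cap L^\infty$ and, for large $k$, $p_k(0)\le P_M$ and $\partial_tn_k(0)\ge0$. They proved that the limit solves
$$\partial_tn-\Delta p-\nu\Delta n=nG(p),\qquad 0\le n\le1,\quad 0\le p\le P_M,\quad p(1-n)=0,$$
with $n\in C_tL^1$, $n,p\in L^\infty_{loc}H^1$, $\partial_tn,\partial_tp\ge0$ and $\partial_tn\in L^2_{loc}$. We call such a limit a *tumor solution*.

After dilating space by $\sqrt\nu$, the function $u=n-1+p/\nu$ solves
$$\partial_tb(u)-\Delta u=f(u),\qquad b(u)=\min(u,0),\tag{1}$$
with $f(u)=(1+b(u))G(\nu u^+)$. For $f=0$, this is the model equation of flow in a partially saturated porous medium. Throughout, $d\ge2$, $f$ is bounded and Lipschitz, and
$$v=u^-=-b(u),\qquad \Gamma=\partial\{v>0\},\qquad \Gamma_t=\{x:(x,t)\in\Gamma\}.$$
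For tumor solutions, $v=1-n$.

### Previous results

The stated aim of [14] is to understand how active motion affects regularity and the free boundary. Its abstract (arXiv version) describes the density as Lipschitz continuous. The paper proves $H^1$ regularity and treats the free boundary formally.

For elliptic–parabolic equations, the weak theory is due to Alt–Luckhaus [1], Otto [13] and Carrillo–Wittbold [2], and a viscosity theory to Kim–Požár [9]. DiBenedetto and Gariepy [4] proved that $v$ is continuous. To my knowledge, the optimal modulus was unknown. Hulshof and Wolanski [8] obtained Lipschitz interfaces for certain monotone flows, under global hypotheses.

In one dimension, following van Duyn–Peletier [5], Kriventsov and Soria-Carro [11] proved spatial Lipschitz bounds and the optimal $C^{1/2}$ regularity of the interface. They point out that there are no local results on smoothness of the free boundary, and they leave open both its worst-case and its generic behavior in higher dimensions. Their flatness theorem [10] concerns two parabolic phases.

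Much more is known when $\nu=0$, and for the Stefan problem [3, 6, 7, 12]. Those theories rest on a reduction to an obstacle problem, which is not available for (1).

### New results

Write $|(x,t)|=\max(|x|,|t|^{1/2})$, and let $Q_r(z)$ be the corresponding ball, a cylinder that is two-sided in time. Suprema are essential suprema. Solutions are distributional, locally bounded, and have $\nabla u\in L^2_{loc}$. Set
$$\omega(r)=\frac1{2\log\frac1r\,\log\log\frac1r}\quad(d=2),\qquad\qquad \omega(r)=\frac{d-2}{2\log\log\frac1r}\quad(d\ge3).$$

**Theorem A (optimal modulus).**

*(a) Let $\partial_tb(u)-\Delta u=F$ in $Q_1$, with $|F|\le M$, $-M\le u\le P$ and $P\ge0$. For every $A>P$,*
$$\operatorname{osc}_{Q_r}v\le A\,\omega(r)\qquad\text{for } r\le r_*(d,M,P,A).$$

*(b) There are a tumor solution with smooth radial data and a time $t_*>0$ such that*
$$\limsup_{r\to0}\ \frac1{\omega(r)}\sup_{|t-t_*|<r^2}\operatorname{osc}_{B_r}v(\cdot,t)=\lim_{r\to0}\ \sup_{Q_r(0,t_*)}u>0 .$$

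So both the modulus and the constant in (a) are optimal. In particular, the tumor density is in general not locally Lipschitz, or even Hölder, continuous.

**Theorem B (flat free boundaries).** *There are positive constants $C,\varepsilon_0$ depending on $d$, and $C_k,\varepsilon_k$ depending on $d$ and $k\geq1$, with the following property. Let $u$ solve (1) in $Q_4$, with*
$$|u-x_d|\le\varepsilon,\qquad \|f\|_\infty+\operatorname{Lip}f\le\varepsilon\le\varepsilon_0.$$
*Then in $Q_1$ we have $|\nabla u-e_d|\le C\varepsilon$, and $\Gamma$ is a graph $x_d=g(x',t)$ with*
$$|g(x',t)-g(y',s)|\le C\varepsilon\,(|x'-y'|+|t-s|^{1/2}).$$
*If also $\varepsilon\le\varepsilon_k$, then $\sup_t\|g(\cdot,t)\|_{C^k}\le C_k$.*

No monotonicity or continuity of $u$ in time is assumed. The exponent $1/2$ is the optimal one found in one dimension in [11].

Call a point of $\Gamma$ *regular* if it lies in a cylinder $Q_r(x_0,t_0)$ such that, after a rotation, a positive multiple of $u(x_0+rx,t_0+r^2t)$ satisfies the hypotheses of Theorem B with $k=d$. The other points form the relatively closed *singular set* $S$, with time slices $S_t$.

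**Theorem C (generic regularity).** *Let $u$ be a tumor solution. More generally, let $u$ be any local solution of (1) such that $\partial_tb(u)\in L^2_{loc}$ and $\partial_tu$ is locally bounded below by positive constants. Then, for almost every $t$,*
$$\mathcal H^{d-2}(S_t)=0\qquad\text{and}\qquad \Gamma_t\setminus S_t\ \text{ is a } C^\infty \text{ hypersurface}.$$
*For tumor solutions with $d=2$, the times with $S_t\neq\emptyset$ form a closed null subset of $(0,\infty)$. On compact time intervals avoiding this set, $n$ and $p$ are uniformly Lipschitz in space. For almost every $t$, $\Gamma_t$ is a finite union of disjoint smooth closed curves.*

Exceptional times do occur. In the example of Section 4, $S_t$ contains a sphere at the first saturation time. I do not claim that the exponent $d-2$ is optimal for $d\geq3$.

## 2. Two standard tools

We use two facts about solutions of $\partial_tb(u)-\Delta u=F\in L^2_{loc}$; see [1, 2, 13]. Their proofs are local.

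**Chain rule.** We have $b(u)\in C_tL^2_{loc}$. For Lipschitz $H$ and a cutoff $\zeta$, one may test the equation with $H(u)\zeta$. The time term is then $-\iint B_H(u)\partial_t\zeta$, where $B_H(u)=\int_0^{b(u)}H$.

**Kato's inequality.** Two solutions with right-hand sides $F_1,F_2$ satisfy
$$\partial_t\big(b(u_1)-b(u_2)\big)^+-\Delta(u_1-u_2)^+\le \mathbf 1_{\{u_1\ge u_2\}}(F_1-F_2)^+.\tag{2}$$

Inequality (2) gives the usual $L^1$ and pointwise comparison principles. Comparing with zero gives $(\partial_t-\Delta)v\le|F|$ and $-\Delta u^+\le|F|$.

## 3. Proof of Theorem A(a)

**Lemma 1.** *There are $\theta,\beta\in(0,1)$ such that the following holds for all small $r$, with $L=\log(1/r)$. If $h\ge A\omega(r)$ and $v\le h$ in $Q_{rL}$, then*
$$v\le(1-L^{-\beta})h\ \text{ in }Q_{\theta r}\qquad\text{or}\qquad v\ge h/4\ \text{ in }Q_{\theta r}.$$

*Proof.* Choose $\mu,\kappa\in(0,1)$ with $(1-\kappa)\mu>P/A$ and $(1+\kappa)^2\mu<1$. Then choose $\theta,\beta$ with
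$$16\theta^2\le\kappa/2,\qquad (1+\kappa)^2\mu/(1-\theta^2)<\beta<1.$$
Replace $u$ by $u(rx,r^2t)/h$. Now $v\le1$ in $Q_L$, $|F|\le r^2L^2$, and $u\le P/h\le L^2$. Put
$$m=2\mu\log L,\qquad a(t)^2=2(1+\kappa)m(\kappa-t),\qquad R=a(-1),\qquad\delta=(\log L)^{-2d}.$$
Note that $R^2/4=(1+\kappa)^2\mu\log L$.

*Case 1: $\int_{B_R}(1-v(x,-1))\,dx\ge\delta$.* Compare $1-v$ in $B_L\times(-1,1)$ with the caloric function on $\mathbb R^d$ whose initial value is $(1-v(\cdot,-1))\mathbf 1_{B_R}$. The latter is at most $e^{-cL^2}$ on $\partial B_L$. Hence, in $Q_\theta$,
$$1-v\ge c\,\delta\exp\Big(-\frac{(R+1)^2}{4(1-\theta^2)}\Big)-e^{-cL^2}-2r^2L^2\ge L^{-\beta}.$$

*Case 2: the integral is less than $\delta$.* For $-1\le t\le\kappa/2$ and $s=|x|/a(t)$, define the $C^1$ function
$$\bar u=s^m-1\quad(s\le1),\qquad \bar u=m\int_1^s\sigma^{1-d}\,d\sigma\quad(s\ge1).$$
Its right-hand side is
$$\bar F=ma^{-2}s^{m-2}\big((1+\kappa)ms^2-(m+d-2)\big)\mathbf 1_{\{s<1\}}.$$
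This is negative only where $s^2\le(1+\kappa/2)^{-1}$, so $\|\bar F^-\|_{L^1}\le L^{-c}=o(\delta)$.

Let $\rho=r^{-2(1-\kappa)/d}<1/r$. For $\rho/2\le|x|\le\rho$ we have, in every dimension,
$$\bar u\ge\frac{(1-\kappa)\mu-o(1)}{\omega(r)}>\frac Ph\ge u.$$
Also $\|F\|_{L^1(B_\rho\times(-1,1))}\le Cr^{2\kappa}L^2=o(\delta)$. At $t=-1$ we have $(b(u)-b(\bar u))^+\le(1-v)\mathbf 1_{B_R}$. So (2) gives $\int_{B_\rho}(b(u)-b(\bar u))^+\le2\delta$ for $-1\le t\le\kappa/2$. Since $\bar u\le-3/4$ in $Q_{4\theta}$,
$$|\{v(\cdot,t)<1/2\}\cap B_{4\theta}|\le8\delta\qquad\text{for }|t|<16\theta^2.\tag{3}$$

Define $\ell$ by $|B_\ell|=16\delta$, so that $\ell=C(\log L)^{-2}$. By (3) and the mean value inequality,
$$u^+(x,t)\le\tfrac12\sup_{B_\ell(x)}u^+(\cdot,t)+r^2L^2\qquad\text{if }B_\ell(x)\subset B_{4\theta}.$$
Iterating $\lfloor2\theta/\ell\rfloor$ times gives $u^+\le1$ in $Q_{2\theta}$.

We finish with De Giorgi's iteration. For $k\in[\frac14,\frac12]$, test with $w\zeta^2$, where $w=(k-v)^+$ and $\zeta$ is a cutoff in $Q_{2\theta}$. Since $w\nabla u=\nabla(w^2/2+ku^+)$, we get
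$$\sup_t\int w^2\zeta^2+\iint|\nabla w|^2\zeta^2\le C\big(1+\|\partial_t\zeta^2\|_\infty+\|\Delta\zeta^2\|_\infty\big)\,|\{v<k\}\cap\operatorname{supp}\zeta|.$$
By the parabolic Sobolev inequality, the numbers $Y_i=|\{v<\frac14+2^{-i-2}\}\cap Q_{\theta(1+2^{-i})}|$ satisfy $Y_{i+1}\le C^{i+1}Y_i^{1+2/(d+2)}$. By (3), $Y_0\le C\delta$. So $Y_i\to0$ if $r$ is small. ∎

Fix a small $r_0$, write $L_i=\log(1/r_i)$, and define
$$r_{i+1}L_{i+1}=\theta r_i,\qquad h_0=\max(M,A\omega(r_0)),\qquad h_{i+1}=\max\big((1-L_i^{-\beta})h_i,\ A\omega(r_{i+1})\big).$$
Then $L_{i+1}-L_i\le2\log L_i$. Hence $\sum L_i^{-\beta}=\infty$ and
$$\omega(r_{i+1})/\omega(r_i)=1-O(L_i^{-1}\log L_i).$$
The ratio $h_i/\omega(r_i)$ is therefore multiplied by at most $1-L_i^{-\beta}/2$ at each step until it reaches $A$, where it stays. So $h_i=A\omega(r_i)$ for large $i$.

If the first alternative of Lemma 1 holds at all steps $j<i$, then $0\le v\le h_i$ in $Q_{r_i}$. Otherwise, let $j<i$ be the first step where it fails. Then $0<v\le h_j$ in $Q_{\theta r_j}$, where $v$ solves a heat equation with bounded source. Interior estimates give
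$$\operatorname{osc}_{Q_{r_i}}v\le Ch_jr_i/r_j\le Ch_i/L_i,$$
because $h_l\le2h_{l+1}$ and $r_{l+1}/r_l\le1/L_{l+1}\le\frac12$.

In both cases $\operatorname{osc}_{Q_{r_i}}v\le A\omega(r_i)$ for large $i$. Since $A>P$ is arbitrary and $\omega(r_{i+1})/\omega(r_i)\to1$, part (a) follows. ∎

From now on, $v$ denotes the continuous representative.

## 4. Proof of Theorem A(b)

**The data.** Let $n^{ini}$ be the multiple of $(1+|\lambda x|^2)\exp(-\sqrt{1+|\lambda x|^2})$ with maximum $\alpha<1$. As a function of $|x|$, it first increases and then decreases. Fix $\lambda$ so small that $\nu|\Delta n^{ini}|\le\frac12G(0)n^{ini}$. The hypotheses of [14] then hold for large $k$.

Until $n$ first reaches $1$, its equation is linear, and $e^{G(0)t/2}\le n/n^{ini}\le e^{3G(0)t/2}$. So, for $\alpha$ close to $1$, the first saturation time $t_1$ satisfies $n(0,t_1)<1$.

The radial profile remains unimodal. To see this, consider the classical solution $n_k$ and let
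$$\Theta(t)=\sup_{r_1\le r_2\le r_3}\big[\min(n_k(r_1,t),n_k(r_3,t))-n_k(r_2,t)\big].$$
If $\Theta(t)>0$, the supremum is attained at a local minimum $r_2$ and local maxima $r_1,r_3$. The equation at these points bounds the upper left derivative of $\Theta$ by $C_k\Theta$. So $\Theta\equiv0$, and unimodality passes to the limit.

**A closing hole.** It follows that $\{v(\cdot,t)=0\}=\{a(t)\le|x|\le\bar a(t)\}$ for $t\ge t_1$. The radii are monotone and right-continuous.

They are also left-continuous. Suppose that $a(t-)>a(t)$. The function $\partial_1n$ is nonnegative and nontrivial in $(B_{a(t-)}\cap\{x_1>0\})\times(0,t)$, where it solves a linear heat equation. By Harnack's inequality it stays positive up to time $t$. This contradicts $n(\cdot,t)=1$ on an annulus inside $B_{a(t-)}$. The argument for $\bar a$ is the same.

In the hole $\{|x|<a(t)\}$ we have $(\partial_t-\Delta)v=-G(0)n\le-c$. So the hole closes at a finite time $t_*$, and $0<a(t)\to0$ as $t\uparrow t_*$.

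For a.e. $t$, the function $u^+(\cdot,t)$ solves $-\Delta q=f(q)$ in the saturated set with zero boundary values, and $f$ is nonincreasing on the relevant range. Let $q_*$ solve the same problem in $B_{\bar a(t_*)}$, and put $P_*=q_*(0)>0$. Points have zero capacity, so $u^+(\cdot,t)\to q_*$ locally uniformly in the punctured ball as $t\uparrow t_*$. Comparison with the solutions in slightly larger balls then gives $\sup_{Q_r(0,t_*)}u\to P_*$. By part (a), applied in small cylinders, the limsup in (b) is at most $P_*$.

**The size of the hole.** Fix $0<A<P'<P_*$, and a small $\rho$ with $q_*>P'$ on $\partial B_\rho$. For small $s>0$ put
$$h(s)=v(0,t_*-s),\qquad a=a(t_*-s),\qquad w=\int_{t_*-s}^{t_*}u\,dt.$$
In $B_\rho$ we have $\Delta w=v(\cdot,t_*-s)-\int f(u)\,dt$, with $0\le f\le C$. Also $-s\le w(0)\le0$, and $P's\le w\le Cs$ on $\partial B_\rho$. If $\mathcal G$ is the Green function of $B_\rho$ with pole $0$, then
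$$P's\le\int_{B_\rho}\mathcal G\,v(\cdot,t_*-s)\le Cs.\tag{4}$$
Since $v(\cdot,t_*-s)\le h(s)\mathbf 1_{B_a}$ in $B_\rho$, we obtain
$$P's\le\frac{h(s)a^2}{2(d-2)}\quad(d\ge3),\qquad\qquad P's\le\frac{h(s)a^2}2\log\frac1a\quad(d=2).\tag{5}$$
In particular, $h(s)/s\to\infty$.

**The lower bound.** Suppose that $h(s)\le A\omega(\sqrt s)$ for all small $s$. Then (5) gives first $a\ge\sqrt s$, and then
$$a(t_*-s)^2\ge4\mu\,s\log\log(1/s)\qquad\text{for some }\mu>1\text{ and all small }s.$$
This is the irregular range in Petrovskii's criterion, and we derive a contradiction as follows.

Let $X$ be Brownian motion with generator $\Delta$, started at $0$. By Khinchin's law of the iterated logarithm, almost surely
$$\limsup_{\sigma\to0}\frac{|X_\sigma|^2}{4\sigma\log\log(1/\sigma)}=1.$$
Take $s$ small and $0<s'<s/4$. With probability at least $c(d)>0$, the path $(X_\sigma,t_*-s'-\sigma)$, $0\le\sigma\le s/2-s'$, stays in the hole and ends with $|X|<\sqrt s$. Itô's formula, followed by Harnack's inequality in $B_{2\sqrt s}\times(t_*-2s,t_*-s/2]$, gives
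$$h(s')\ge c\inf_{B_{\sqrt s}}v(\cdot,t_*-s/2)-Cs\ge c'h(s)-C's>0.$$
Letting $s'\to0$ contradicts $v(0,t_*)=0$.

So $h(s)>A\omega(\sqrt s)$ along a sequence $s\to0$. Put $r=\sqrt s\,\log^2(1/s)$, so that $\omega(r)\sim\omega(\sqrt s)$. By (4) and radial monotonicity,
$$v(re_1,t_*-s)\le Cs/r^2=o(\omega(r)).$$
Hence the limsup in (b) is at least $A$. Let $A\uparrow P_*$. ∎

## 5. Proof of Theorem B

The usual improvement of flatness fails here, because the slope of $u^+$ may jump in time. We show instead that flatness *persists* at all scales. Tangential differences do improve, and in the elliptic phase they control the change of the normal slope from one scale to the next.

For $z=(\bar x,\bar t)\in\Gamma$, say that $u$ is *$\eta$-flat at $(z,\sigma)$* if $|u-(x_d-\bar x_d)|\le\eta\sigma$ in $Q_\sigma(z)$. Write $\chi=\mathbf 1_{\{x_d<0\}}$. We use repeatedly that $b(u_1)-b(u_2)$ is $u_1-u_2$ times a function with values in $[0,1]$.

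### 5.1. A compactness lemma

**Lemma 2.** *Let $w_j$ and $0\le\chi_j\le1$ be defined on cylinders exhausting $\mathbb R^{d+1}$. Assume:*

*(i) $\partial_t(\chi_jw_j)-\Delta w_j\to0$ in $L^\infty_{loc}$, and on each compact subset of $\{x_d\neq0\}$ we have $\chi_j=\chi$ for large $j$;*

*(ii) $\limsup_j\sup_{Q_R}|w_j|\le CR$ for $R\ge2$;*

*(iii) $\lim_{s\to\infty}\limsup_j\sup_{|t|<s^2}|\nabla w_j(se_d,t)|=0$.*

*Then a subsequence converges to a constant $c$, locally uniformly in $\{x_d<0\}$. It converges to $c$ in $L^\infty_{loc}(\mathbb R^{d+1})$ if, in addition,*

*(iv) $\lim_{\theta\to0}\limsup_j\sup_{Q_R\cap\{|x_d|<\theta\}}|w_j-c|=0$ for every $R$.*

*Proof.* A weak-$*$ limit $w$ solves $\partial_t(\chi w)=\Delta w$ and grows at most linearly. By interior estimates, the convergence is locally uniform in $\{x_d<0\}$.

Consider first a solution of linear growth that depends only on $(x_d,t)$. It is affine in $x_d$ for $x_d>0$. If its slope there vanishes for a.e. $t$, then it is constant. Indeed, after mollification in time it is $C^1$ across $x_d=0$, so its even reflection from $\{x_d<0\}$ is an entire caloric function of linear growth.

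Now mollify $w$ in $(x',t)$. Testing with $w\zeta^2$ gives $\iint_{Q_R}|\nabla w|^2\le CR^{-2}\iint_{Q_{2R}}w^2$, and the same holds for all $x'$-derivatives. Thus $\iint_{Q_R}|\nabla_{x'}^kw|^2\le C_kR^{d+4-2k}$, and $w$ is a polynomial in $x'$. By the growth bound,
$$w=a(x_d,t)\cdot x'+w_0(x_d,t),$$
where $a$ is a bounded solution and hence constant. This representation survives removing the mollification. By (iii), $a=0$ and $w_0$ has zero slope for $x_d>0$. So $w$ is a constant $c$.

Assume (iv), and take any bounded sequence of times $t_j$ outside the exceptional null sets. A subsequence of $w_j(\cdot,t_j)$ converges locally uniformly in $\{x_d>0\}$ to a harmonic function with linear growth and boundary value $c$. This function is $c+\alpha x_d$, and $\alpha=0$ by (iii). Together with (iv), this proves the last assertion. ∎

### 5.2. Tangential differences

**Lemma 3.** *There are $\eta_0,C$ depending only on $d$ with the following property. Let $u$ solve (1) in $Q_{20}$, with $0\in\Gamma$ and $\|f\|_\infty+\operatorname{Lip}f\le\eta\le\eta_0$. Suppose that $u$ is $\eta$-flat at $(z,\sigma)$ whenever $z\in\Gamma\cap Q_{10}$ and $r\le\sigma\le10$. If $\xi\perp e_d$ and $0<r\le|\xi|\le1$, then there is $\lambda$ with $|\lambda|\le3\eta|\xi|$ such that*
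$$\sup_{Q_\sigma}|u(x+\xi+\lambda e_d,t)-u(x,t)|\le C\eta\,(|\xi|+r^{1/2})\,\sigma^{1/2}\qquad(r\le\sigma\le1).$$

*Proof.* We first note that
$$|u(x,t)-u(y,t)-(x_d-y_d)|\le C\eta(|x-y|+r)\qquad\text{in }Q_3.\tag{6}$$
Indeed, if $z$ has distance $s\ge r$ from $\Gamma$, then $Q_s(z)$ lies in one phase. Flatness and interior estimates for the heat or Laplace equation give $|\nabla u-e_d|\le C\eta$ in $Q_{s/2}(z)$. If the distance is at most $2r$, flatness gives $\operatorname{osc}_{Q_r(z)}(u-x_d)\le C\eta r$. Chaining balls of radius $r$ along the segment $[x,y]$ proves (6).

For $z\in\Gamma\cap Q_1$, flatness at $(z,2|\xi|)$ provides $\lambda(z)$, with $|\lambda(z)|\le3\eta|\xi|$, such that the spatial translate $z+\xi+\lambda(z)e_d$ lies in $\Gamma$. Put
$$D_z=u(\cdot+\xi+\lambda(z)e_d,\cdot)-u,\qquad\Phi(z,\sigma)=\sup_{Q_\sigma(z)}|D_z|,\qquad\delta(z)=1-|z|.$$
It suffices to bound
$$\Lambda=\sup\Big\{\frac{\Phi(z,\sigma)}{\eta\,\sigma^{1/2}\,(|\xi|\delta(z)^{-1/2}+r^{1/2})}\ :\ z\in\Gamma\cap Q_1,\ r\le\sigma\le\delta(z)\Big\}.$$
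Flatness at the two points gives $\Phi\le2\eta\sigma$, and (6) gives $\Phi\le C\eta|\xi|$. So the quotient is at most $C\min(\sigma/r,\ \delta(z)/\sigma)^{1/2}$, and $\Lambda<\infty$.

We use a blow-up argument in the manner of Simon [15]. Suppose that $\eta_j\to0$ and $\Lambda_j\to\infty$. Choose $(z_j,\sigma_j)$ with quotient at least $\Lambda_j/2$, and let $\kappa_j=\Phi(z_j,\sigma_j)$. Then
$$r_j\ll\sigma_j\ll\delta(z_j),\qquad\eta_jr_j\ll\kappa_j.$$
With $z_j=(x_j,t_j)$, set $w_j=D_{z_j}(x_j+\sigma_jx,t_j+\sigma_j^2t)/\kappa_j$. For each fixed $R>0$ and large $j$,
$$\sup_{Q_1}|w_j|=1,\qquad\sup_{Q_R}|w_j|\le2R^{1/2}.\tag{7}$$
Condition (i) of Lemma 2 follows from flatness at the two points and the Lipschitz bound on $f$. Conditions (ii) and (iii) follow from (7) and interior estimates for the Laplacian.

To check (iv), fix $\theta<1<R$ and let $z'\in\Gamma\cap Q_{R\sigma_j}(z_j)$. By the definition of $\Lambda_j$, we have $\Phi(z',\theta\sigma_j)\le3\theta^{1/2}\kappa_j$ for large $j$. By (6),
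$$D_{z_j}-D_{z'}=l+O\big(\eta_j(|l|+r_j)\big),\qquad l=\lambda(z_j)-\lambda(z').$$
This gives first $|l|\le C_R\kappa_j$, and then
$$\operatorname{osc}_{Q_{\theta\sigma_j}(z')}D_{z_j}\le(6\theta^{1/2}+o(1))\kappa_j.$$
The rescaled free boundaries converge to $\{x_d=0\}$ locally in Hausdorff distance, so (iv) follows.

Thus $w_j\to c$ in $L^\infty_{loc}$. The second part of (7), with $R\to0$, gives $c=0$. This contradicts the first part. ∎

### 5.3. Flatness persists

**Proposition 4.** *Under the hypotheses of Theorem B, with $\varepsilon_0$ small, $u$ is $C\varepsilon$-flat at every $(z,\sigma)$ with $z\in\Gamma$, $0<\sigma\le1$ and $|z|\le2+\sqrt\sigma$.*

*Proof.* Otherwise there is a sequence of solutions, and numbers $\eta\to0$ with $\varepsilon/\eta\to0$, such that $\eta$-flatness fails at some such pair. We mostly omit the index $j$ of the sequence.

Choose a failing pair $(z,r)$ with $r$ larger than half the supremum of the failing radii, and translate $z$ to the origin. Then $|u-x_d|\le2\varepsilon$, so $r\le2\varepsilon/\eta\to0$. Since $\sqrt\sigma-\sqrt r\ge\sqrt\sigma/4$ for $\sigma\ge2r$,
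$$u\text{ is }\eta\text{-flat at }(z',\sigma)\quad\text{if }z'\in\Gamma,\quad 2r\le\sigma\le1,\quad|z'|\le\sqrt\sigma/4.\tag{8}$$

*Step 1: the slope in the elliptic phase.* Let $Kr\le\rho\le1/K$, with $K=K(d)$ large. Put
$$\ell=\rho^{2/3},\qquad r'=\max(2r,(40\ell)^2),\qquad h=(r')^{1/4}\rho^{3/4}.$$
By (8), Lemma 3 applies to $u(\ell x,\ell^2t)/\ell$, with $r'/\ell$ in place of $r$. Take $\xi=he_i/\ell$ for $i<d$. We obtain vectors $\tau_i=e_i+O(\eta)e_d$ with
$$\sup_{Q_{2\rho}}|u(x+h\tau_i,t)-u(x,t)|\le C\eta\big(h(\rho/\ell)^{1/2}+(r'\rho)^{1/2}\big).$$

For a.e. $|t|<\rho^2$, we have $-\Delta u=f(u)$ and $|u-x_d|\le2\eta\rho$ in $B_{3\rho/4}(\rho e_d)$. Hence $|D^2u|\le C\eta/\rho$ in $B_{\rho/2}(\rho e_d)$. Taylor's formula then gives
$$|\partial_{\tau_i}u|\le C\eta E(\rho)\ \text{ in }B_{\rho/4}(\rho e_d),\qquad E(\rho)=\rho^{1/12}+(r/\rho)^{1/4}.$$
Since $|\Delta\partial_{\tau_i}u|\le C\eta$, it follows that $\rho|D^2u\,\tau_i|\le C\eta E(\rho)$ at $\rho e_d$. The equation $|\Delta u|\le\eta$ controls the remaining entry of the Hessian, so
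$$\rho\,|D^2u(\rho e_d,t)|\le C\eta E(\rho)\qquad\text{for a.e. }|t|<\rho^2.$$

Let $\rho_1=(\varepsilon/\eta)^{1/2}$, so that $r\ll\rho_1\ll1$. The bound $|u-x_d|\le2\varepsilon$ gives $|\nabla u(\rho_1e_d,t)-e_d|\le C\eta\rho_1$. Integrating the Hessian estimate along the axis, we get, for fixed $s\ge K$ and large $j$,
$$|\nabla u(sre_d,t)-e_d|\le C\eta\,(\rho_1^{1/12}+s^{-1/4})\qquad\text{for a.e. }|t|<s^2r^2.\tag{9}$$

*Step 2: compactness.* Define $w_j$ by $u(rx,r^2t)/r=x_d+\eta w_j$. By (8) and (9), conditions (i)–(iii) of Lemma 2 hold. Let $c$ be the resulting constant.

To prove (iv), fix $\bar z=(\bar x',0,\bar t)\in Q_R$, and choose $M$ with $|w_j-c|\le M$ in $Q_{R+2}$. Put $s=x_d+\theta$. On the cylinder $\{|x'-\bar x'|<1,\ 0<s<1,\ |t-\bar t|<1\}$, consider
$$\phi=c+\theta+M\big(|x'-\bar x'|^2+(t-\bar t)^2+s\big)+(dM+1)s(1-s).$$
Since $-\Delta\phi\ge|\partial_t\phi|+1$, the function $x_d+\eta\phi$ has right-hand side at least $\eta$, which exceeds that of $x_d+\eta w_j$. For large $j$ we have $w_j\le\phi$ near the parabolic boundary. On the face $s=0$, this uses the convergence in $\{x_d<0\}$. By comparison, $w_j\le c+C_R\theta$ in $Q_\theta(\bar z)$. The barrier $2c-\phi$ gives the matching lower bound.

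Thus $w_j\to c$ uniformly in $Q_1$. Since $0\in\Gamma$, we must have $c=0$. But failure of flatness at $(0,r)$ means that $\sup_{Q_1}|w_j|>1$, a contradiction. ∎

Proposition 4 gives $|x_d-y_d|\le C\varepsilon|(x,t)-(y,s)|$ for any two points of $\Gamma\cap Q_2$. So $\Gamma$ is a graph with the stated modulus. The proof of (6), with $r\to0$, gives $|\nabla u-e_d|\le C\varepsilon$ in $Q_{3/2}$.

### 5.4. Higher regularity

We use the partial hodograph transform of Kinderlehrer and Nirenberg. Define $\phi$ in $Q_{5/4}$ by $u(y',y_d+\phi(y,t),t)=y_d$, and put $W=\nabla\phi$. Then $|\phi|+|W|\le C\varepsilon$ and $g=\phi|_{y_d=0}$.

Test (1) with $\zeta(x',t)H(u)$, where $\zeta,H\in C_c^\infty$. Use the chain rule in the form $B_H(u)=-\int_{-\infty}^0H(s)\mathbf 1_{\{u<s\}}\,ds$, and change variables. This gives, in distributions,
$$\chi\partial_t\phi-\Delta\phi=\operatorname{div}N(W)-f(y_d)(1+W_d),\qquad N(W)=-\frac{|W|^2}{1+W_d}\,e_d.\tag{10}$$

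Let $\|\cdot\|_m$ be the norm of $L^2_{y_d,t}H^m_{y'}$. We show by induction that $W$ is locally bounded in this norm if $\varepsilon$ is small depending on $m$. The case $m=0$ is clear.

Assume the bound for $m-1$. Let $\mathcal M$ be the Fourier multiplier $\min(\langle\xi'\rangle,\lambda)^m$, where $\lambda\ge1$. Between two given cylinders, choose cutoffs $0\le\zeta_l\le1$ with $\zeta_{l+1}=1$ on $\operatorname{supp}\zeta_l$ and $\|\zeta_l\|_{C^{m+1}}\le C_m^{l+1}$. Set $X_l=\|\mathcal M(\zeta_lW)\|_0$, and note that $X_l\le C\lambda^m$.

The function $\zeta_l\phi$ solves
$$(\chi\partial_t-\Delta)(\zeta_l\phi)=\operatorname{div}\big(\zeta_lN(W)-\phi\nabla\zeta_l\big)+h_l,$$
where
$$h_l=\chi\phi\,\partial_t\zeta_l-\nabla\zeta_l\cdot(W+N(W))-\zeta_lf(y_d)(1+W_d).$$
By the induction hypothesis and Moser's inequality, $\|h_l\|_{m-1}+\|\phi\nabla\zeta_l\|_m+\|\zeta_l\phi\|_m\le C_m^{l+1}$. Testing with $\mathcal M^2(\zeta_l\phi)$, after mollifying in time, yields
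$$\sup_t\|\chi\mathcal M(\zeta_l\phi)(t)\|_{L^2}+X_l\le C\|\mathcal M(\zeta_lN(W))\|_0+C_m^{l+1}.\tag{11}$$

Let $V=\zeta_{l+1}W$, and let $V_\lambda$ be a smooth truncation of $V$ at tangential frequency $\lambda$. Then $|V_\lambda|\le C\varepsilon$ and $\|V_\lambda\|_m+\lambda^m\|V-V_\lambda\|_0\le C_mX_{l+1}$. Since $N$ vanishes to second order, Moser's inequalities give
$$\|\mathcal M(\zeta_lN(V))\|_0\le\|\zeta_lN(V_\lambda)\|_m+\lambda^m\|N(V)-N(V_\lambda)\|_0\le C_m\varepsilon X_{l+1}+C_m^{l+1}.$$
So $X_l\le C_m\varepsilon X_{l+1}+C_m^{l+1}$. If $C_m^2\varepsilon\le\frac12$, iteration bounds $X_0$ and $X_1$ independently of $\lambda$. Letting $\lambda\to\infty$ completes the induction.

By (11), the function $\psi=\zeta_0\phi(\cdot,t)$ is bounded in $L^2(\{y_d<0\};H^m_{y'})$, uniformly in $t$. Finally,
$$\|\psi(\cdot,0)\|^2_{H^{m/2}}\le2\|\psi\|_{L^2(\{y_d<0\};H^m)}\|\partial_d\psi\|_{L^2}\le C_m.$$
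Take $m$ large and apply Sobolev's embedding. This bounds $\|g(\cdot,t)\|_{C^k}$ for a.e. $t$, and by continuity of $g$ for every $t$. Theorem B is proved. ∎

## 6. Proof of Theorem C

The idea is that, apart from one thin class, a singular point forces the free boundary to sweep a volume comparable to $r^d$ in time $r^2$. The total volume available is finite.

### 6.1. Strict monotonicity and the hitting time

**Lemma 5.** *Let $u$ solve (1) in $B_R\times(t_1,t_2)$, with $\partial_tu\ge0$, $\partial_tb(u)\in L^2_{loc}$ and $R^2\operatorname{Lip}f\le1$. Suppose that $\partial_tu\ge c_0>0$ in $B_\rho\times(t_1,t_2)$, where $\rho\le R/2$. Then, for $t'>t_1$,*
$$\partial_tu\ge c(d,c_0,\rho,R,t'-t_1)>0\qquad\text{in }B_{R/2}\times(t',t_2).$$

*Proof.* Let $\sigma(t)$ be smooth and nondecreasing, equal to $\rho/2$ near $t_1$ and to $3R/4$ for $t\ge t'$. Put $\phi=c_1\big((\sigma(t)-|x|)^+\big)^K$. Choose $K$ large, so that $\Delta\phi\ge\partial_t\phi+R^{-2}\phi$ for $|x|\ge\rho/2$. Then choose $c_1$ so that $\phi\le c_0$.

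For small $s>0$, let $u_1=u+s\phi$ and $u_2=u(\cdot,\cdot+s)$. Since $b(u_1)=b(u)+\min(s\phi,v)$ and $\partial_tv\le0\le\partial_t\phi$, we have $\partial_tb(u_1)-\Delta u_1\le f(u_1)$ for $|x|>\rho/2$. Moreover, $u_1\le u_2$ in $B_\rho$, outside $B_{3R/4}$, and near the initial time. Test (2) with $\psi=R^2-|x|^2$:
$$\frac d{dt}\int(b(u_1)-b(u_2))^+\psi+2d\int(u_1-u_2)^+\le\int(u_1-u_2)^+.$$
Hence $u_1\le u_2$. Letting $s\to0$ gives $\partial_tu\ge\phi$. ∎

*Tumor solutions satisfy the hypotheses of Theorem C.* By Theorem A, $n$ is uniformly continuous on compact time intervals in $(0,\infty)$. It is also integrable and nondecreasing in time. So on a bounded time interval, $n<1$ outside a fixed ball.

There, $\partial_tn\ge0$ solves a linear heat equation. If it vanished at a point, the strong maximum principle would make $n$, at earlier times, a positive solution of $\Delta n+G(0)n=0$ in an exterior domain. This is impossible, because such a domain contains balls whose first eigenvalue is less than $G(0)$. So $\partial_tn>0$ far away. Lemma 5, applied along chains of balls, then gives a positive lower bound for $\partial_tu$ on every compact set.

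We now work near a point of $\Gamma$, in a cylinder where $\partial_tu\ge c_0>0$. There $\{v>0\}=\{t<T(x)\}$ for a *hitting time* $T$, and
$$T(y)\le t+v(y,t)/c_0.\tag{12}$$
Since $v$ is continuous, (12) shows that $T$ is continuous. So $\Gamma$ is locally the graph of $T$ over a ball.

**Lemma 6.** *Let $u$ be a bounded solution in $B_{2R}\times J$, with $J$ a bounded interval, right-hand side $F\in L^\infty$, and $\partial_tu\ge c>0$. Then $\hat T(x)=|\{t\in J:v(x,t)>0\}|$ is bounded in $H^1(B_R)$ in terms of $d,c,R,|J|,\|u\|_\infty$ and $\|F\|_\infty$.*

*Proof.* Let $H(u)=\min(v/\epsilon,1)$. Test with $H(u)\zeta(x)$ and integrate the term containing $\nabla\zeta$ by parts. This gives
$$\epsilon^{-1}\iint_{(B_R\times J)\cap\{0<v<\epsilon\}}|\nabla v|^2\le C.$$
For each $x$, the set $\{t:0<v(x,t)<\epsilon\}$ has length at most $\epsilon/c$. By Cauchy–Schwarz, $\int_JH(u)\,dt$ is bounded in $H^1(B_R)$, uniformly in $\epsilon$. Let $\epsilon\to0$. ∎

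In particular, $T\in H^1_{loc}$.

### 6.2. Blow-ups

Let $t_0=T(x_0)$. We distinguish two kinds of fast points.

* $x_0$ is of *type I* if there is $c>0$ such that, for every $\theta>0$, there are arbitrarily small $r$ with
$$|\{x\in B_r(x_0):|T(x)-t_0|<\theta r^2\}|\ge cr^d.$$
* $x_0$ is of *type II* if there are $c>0$ and arbitrarily small $r$ with
$$|\{x\in B_r(x_0):|T(x)-t_0|<r^2,\ \nabla T(x)\ne0\}|\ge cr^d.$$

For $i\ge i_0$, put $r_i=2^{-i}$ and
$$h_i=\max_{\overline B_{r_i}(x_0)}v(\cdot,t_0-r_i^2)\ge c_0r_i^2,\qquad u_i(x,t)=\frac{u(x_0+r_ix,t_0+r_i^2t)}{h_i}.$$
Call $i$ a *record* if $6^ih_i\ge6^lh_l$ for all $i_0\le l\le i$. Since $6^ih_i\to\infty$, there are infinitely many records.

**Lemma 7.** *Suppose that $x_0$ is of neither type. Then every sequence of records tending to infinity has a subsequence along which $u_i\to U$ locally uniformly in $\mathbb R^d\times(-\infty,\tau)$, for some $\tau>0$. Here $U=U(x)$ is a nonzero harmonic polynomial of degree at most two, and $U(0)=0$.*

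*Proof.* Let $v_i=u_i^-$, and let $T_i$ be the rescaled hitting time. At a record, $v_i\le6^l$ in $Q_{2^l}$ for $0\le l\le i-i_0$. The right-hand sides $(r_i^2/h_i)f(h_iu_i)$ are uniformly bounded. Pass to a subsequence such that
$$r_i^2/h_i\to\gamma\ge0,\qquad\max_{\overline B_1}T_i\to\tau\in[0,\infty].$$

Let $t_1<t_2<\tau$. The time average of $u_i$ over $(t_1,t_2)$ is locally bounded below and, by the equation, has locally bounded Laplacian. It is negative at some point of $\overline B_1$. By Harnack's inequality these averages are locally bounded, and hence locally equicontinuous. By monotonicity in time, $u_i$ is locally bounded in $\{t<\tau\}$, uniformly in $i$.

By Theorem A, along a subsequence $v_i\to V$ locally uniformly and $u_i\rightharpoonup U$ in $\{t<\tau\}$. The limits satisfy
$$-\partial_tV-\Delta U=\gamma f(0),\qquad U\ge-V,\qquad\max_{\overline B_1}V(\cdot,-1)=1.$$
In $\{V>0\}$ we have $U=-V$. There, $\partial_tv_i\to\partial_tV$ locally uniformly, the function $\partial_tV$ is caloric, and $\partial_tV\le-c_0\gamma$.

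*Case 1: $V$ has no zero.* Then $\tau=0$, because $v_i(0,0)=0$. It follows that $T_i\to0$ uniformly in $B_1$. So $x_0$ is of type I, which is excluded.

*Case 2: $V$ has a zero and depends on time.* We claim that there is a point $(y,t_1)$ with
$$V(y,t_1)>0>\partial_tV(y,t_1),\qquad V(y',t_1)=0\ \text{ for some }y'.$$
Start from any point $(y,t_1)$ satisfying the first condition, and let $t_2=\sup\{t<\tau:V(y,t)>0\}$. By the strong maximum principle, $\partial_tV(y,t)<0$ for $t_1\le t<t_2$. So the claim holds if $V$ has a zero before time $t_2$.

Otherwise $V>0$ for $t<t_2$, $t_2<\tau$, and $V(y,t_2)=0$. The strong maximum principle forces $\gamma>0$, so (12) gives $T_i\le t_2+Cv_i(\cdot,t_2)$. Since $\tau>t_2$, the function $V(\cdot,t_2)$ is positive somewhere. At such a point $\partial_tV<0$, again by the strong maximum principle. This proves the claim.

By Lemma 5, there is an open interval $J\ni t_1$ such that, for every $R$ and all large $i$, $\partial_tu_i\ge c_R>0$ in $B_{2R}\times J$. Take $J$ small and $B_R\ni y,y'$. Let $\hat T_i$ be the truncation of $T_i$ to $\overline J$. By Lemma 6, it is bounded in $H^1(B_R)$.

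On a fixed ball around $y$, $\hat T_i=\sup J$. On a fixed ball around $y'$, it is at most $(t_1+\sup J)/2$, because $\hat T_i\le t_1+v_i(\cdot,t_1)/c_R$. Poincaré's inequality gives $\int_{B_R}|\nabla\hat T_i|\ge c$, and then Cauchy–Schwarz gives $|\{\nabla\hat T_i\neq0\}\cap B_R|\ge c$. So $x_0$ is of type II, which is excluded.

*Case 3: $V$ is independent of time.* Then $\gamma=0$. For a.e. $t$, $U(\cdot,t)$ is harmonic and equals $-V$ on a nonempty open set. So $U$ is independent of time. Uniform convergence of the time averages, together with monotonicity, gives $u_i\to U$ locally uniformly.

Since $U\ge-C(1+|x|)^{\log_26}$, the function $U$ is a polynomial of degree at most two. If $\tau=0$, then $T_i\to0$ on a ball in $B_1\cap\{V>0\}$, and $x_0$ is of type I. Hence $\tau>0$. Finally, $U(0)=0$ because the origin lies on the free boundary of every $u_i$. ∎

Suppose that some limit in Lemma 7 has $\nabla U(0)\ne0$. After a rotation, $u_i(\rho x,\rho^2t)/(\rho|\nabla U(0)|)$ is within $C\rho+o(1)$ of $x_d$ in $Q_4$, and its nonlinearity has size $O(\rho)$. So Theorem B applies for every $k$, and we conclude:
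$$\nabla U(0)\ne0\ \Longrightarrow\ (x_0,t_0)\text{ is regular and, for each }k,\ \Gamma_{t_0}\text{ is }C^k\text{ near }x_0.\tag{13}$$

### 6.3. The size of the singular set

Call $E\subset\mathbb R^d$ *negligible* if $\mathcal H^{d-2}(E\cap\{T=t\})=0$ for a.e. $t$. Countable unions of negligible sets are negligible. By Fatou's lemma, $E$ is negligible if the graph of $T|_E$ can be covered by sets $B_{\rho_j}(x_j)\times I_j$ with both $\sup_j\rho_j$ and $\sum_j\rho_j^{d-2}|I_j|$ arbitrarily small.

**Points of type I.** Fix the constant $c$ in the definition, and let $\theta>0$. Apply Vitali's lemma in the metric $\max(|x|,|t/\theta|^{1/2})$. We get disjoint small cylinders of radius $\rho_j$ and height $2\theta\rho_j^2$ whose fivefold dilations cover the graph over these points.

The parts of the graph in these cylinders have disjoint projections, of volume at least $c\rho_j^d$. So $\sum\rho_j^d\le C/c$, and the covering sum is at most $C\theta/c$. Since $\theta$ is arbitrary, these points are negligible.

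**Points of type II.** These form a Lebesgue null set. Indeed, a density point of $\{\nabla T=0\}$ is not of type II. At almost every other point, $T$ is approximately differentiable with nonzero gradient, so $|\{|T-t_0|<r^2\}\cap B_r(x_0)|=o(r^d)$.

Repeat the preceding covering argument with $\theta=1$, using only balls contained in an open neighborhood of this null set of volume $\epsilon$. The covering sum is at most $C\epsilon/c$. So these points are negligible too.

**The remaining singular points.** Let $E$ be the set of these points. Following the strategy of Figalli, Ros-Oton and Serra [6], we combine a dimension bound for $E$ with a bound on how fast it is swept away.

Let $x_0\in E$. By (13), every limit in Lemma 7 is a homogeneous quadratic. Thus $h_{i+1}/h_i\to1/4$ along the records. Since $6/4>1$, every large record is followed by another one, and so all large $i$ are records.

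Fix a large power of two $R=R(d)$. For $m$ large, depending on $x_0$, the following two properties hold.

1. $T(y)\le T(x_0)+|y-x_0|^{3/2}$ for $|y-x_0|\le r_m$. This follows from (12) and $h_i=r_i^{2+o(1)}$.
2. For each $i\ge m$, there is a nonzero homogeneous harmonic quadratic $q$ such that $|u(x_0+r_i\,\cdot,T(x_0))-q|\le\|D^2q\|$ in $B_R$. This follows from Lemma 7. Time slices of $u$ are understood as left limits.

Let $E_m$ be the set of points of $E$ where both hold. Take $x,y\in E_m$ with $y=x+r_i\zeta$, $|\zeta|\le1$ and $i\ge m$. Let $q_x,q_y$ be the corresponding quadratics, and put $N=\|D^2q_x\|+\|D^2q_y\|$.

The slices $u(\cdot,T(x))$ and $u(\cdot,T(y))$ are ordered. So the harmonic function $H=q_x-q_y(\cdot-\zeta)$ is bounded on one side by $N$ in $B_{R-1}$. Also $|H(0)|\le N$. By Harnack's inequality and interior estimates,
$$\|D^2q_x-D^2q_y\|\le CN/R^2,\qquad|D^2q_x\,\zeta|=|\nabla H(\zeta)|\le CN/R.$$
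The first bound gives $N\le3\|D^2q_x\|$. The second then places $\zeta$ within $C/R$ of a hyperplane that depends only on $q_x$.

Therefore $E_m\cap\overline B_{r_i}(x)$ is covered by $CR^{d-1}\le R^{d-3/4}$ balls of radius $r_i/R$ centered in $E_m$. By iteration, $E_m$ is covered by $C_m\rho^{-d+3/4}$ such balls of radius $\rho=R^{-l}r_m$. By property 1, $T|_{E_m}$ oscillates by at most $2\rho^{3/2}$ in each ball. The covering sum is at most
$$C_m\,\rho^{-d+3/4}\,\rho^{d-2}\,\rho^{3/2}=C_m\rho^{1/4}\to0.$$
So each $E_m$ is negligible. This proves that $\mathcal H^{d-2}(S_t)=0$ for a.e. $t$.

### 6.4. Smoothness of the regular part

Monotone functions are differentiable almost everywhere. So for a.e. $t_0$ we have $|\{|T-t_0|<s\}|=O(s)$ as $s\to0$. Let $(x_0,t_0)$ be a regular point at such a time, with local graph $g$. Then
$$\|g(\cdot,t_0+s)-g(\cdot,t_0-s)\|_{L^1}=O(s).$$
We interpolate with the uniform $C^d$ bound, in $d-1$ variables. This shows that the supremum of the difference is $O(s^{d/(2d-1)})=o(s^{1/2})$. Hence $|\{|T-t_0|<r^2\}\cap B_r(x_0)|=o(r^d)$, and $x_0$ is of neither type.

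Near a regular point, $\partial_eu\ge c>0$ for some direction $e$, and $h_i\le Cr_i$. So the limits in Lemma 7 satisfy $\partial_eU>0$. By (13), $\Gamma_{t_0}\setminus S_{t_0}$ is $C^k$ for every $k$.

Finally, let $d=2$ and let $u$ be a tumor solution. Since $\mathcal H^0$ is counting measure, $S_t$ is empty for a.e. $t$. By §6.1, $\Gamma$ is compact over compact time intervals, so the set of singular times is closed in $(0,\infty)$.

Over a compact interval without singular times, finitely many of the cylinders in Theorem B cover $\Gamma$. Together with interior estimates away from $\Gamma$, this gives the spatial Lipschitz bound. For almost every such time, $\Gamma_t$ is a compact smooth one-dimensional submanifold, hence a finite union of disjoint closed curves. ∎
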